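# Weakly self-avoiding lattice trees and the Brownian tree

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the weakly self-avoiding lattice trees of Borgs, Chayes, van der Hofstad and Slade, in which an $n$-vertex tree embedded in $\mathbb Z^d$ pays $e^{-\beta}$ for each self-intersection. Those authors proved convergence to integrated super-Brownian excursion (ISE) for $\beta=0$, and expected it for $d>8$ and small $\beta$. We prove this, and show that the whole tree, with its graph metric and embedding, converges to the Brownian tree. If $d$ is large, or if $d>8$ and the model is sufficiently spread out, the result holds for every $\beta\in[0,\infty]$, and so covers uniform lattice trees of fixed size. For $d=8$ we obtain the same limit when $\beta\log n$ is small. For $d<8$ we obtain it when $\beta n^{(8-d)/4}\to0$, and we prove that this scale is sharp.

## 1 Introduction

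A lattice tree differs from a branching random walk in that it may not intersect itself. This constraint is expected to be irrelevant on large scales above eight dimensions, and relevant below. Borgs, Chayes, van der Hofstad and Slade [6] introduced a family of measures on embedded trees with $n$ vertices, indexed by a penalty $\beta$, which runs from a mean-field model at $\beta=0$ to uniform lattice trees at $\beta=\infty$. Their main theorem states that at $\beta=0$ the rescaled mass distribution converges to ISE. They expected the same for $d>8$ and small $\beta$, but did not prove it.

We prove this statement in a stronger topology, which controls every vertex of the tree and the distances between vertices. We also allow $\beta$ to depend on $n$. This gives a result in every dimension, and locates the scale at which mean-field behaviour breaks down for $d<8$.

The earlier results known to us concern the two ends of the family. At $\beta=0$, convergence of the whole embedded tree follows from the theory of discrete snakes [19, 1]. At $\beta=\infty$ in high dimensions, Hara and Slade [15] found the asymptotic number of lattice trees, and Derbez and Slade [11] proved convergence to ISE and of finite-dimensional backbone distributions. For critical spread-out trees conditioned to survive, rather than to have a given size, the moment measures, range, historical process and skeletons are treated in [17, 18, 8, 9]. Two-point estimates by other methods are in [12, 13]. Blanc-Renaudie and Hutchcroft [5] recently proved convergence of high-dimensional percolation clusters as embedded metric measure spaces, conditioned to have at least a given size. As far as we know, our theorem is new for trees of fixed size even at $\beta=\infty$.

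We use a single lace expansion, that of [7, 14], with the bootstrap described in [22] and inequalities of tree-graph type [2]. We avoid the further expansions of [15, 11] by localising the interaction near branch points. Related localisations appear for percolation in [5, 10]. Singling out the block of the expansion that contains a given point is a device from [20], and the final contour integral is as in [11, 6].

The method is perturbative, and it does not give the full expected picture. We do not treat large $\beta$ for the nearest-neighbour model in every $d>8$, or fixed $\beta>0$ in $d=8$. For $4\le d\le7$, we prove failure of the Brownian limit only when $\beta n^{(8-d)/4}$ is small and does not tend to zero.

## 2 Results

Let $D$ be the uniform distribution on $\{x\in\mathbb Z^d:\|x\|_1=1\}$ (the *nearest-neighbour* model) or on $\{x:0<\|x\|_\infty\le L\}$ (the *spread-out* model). Put $v_0=\sum_x|x|^2D(x)$.

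A *configuration* is a rooted plane tree $T$ with a map $\varphi:T\to\mathbb Z^d$ that sends the root to $0$. Let $\xi_i$ be the number of children of $i$, and let $I$ be the number of unordered pairs of distinct vertices with the same image. For $\beta\in[0,\infty]$, set $\lambda=1-e^{-\beta}$ and

$$w_z(T,\varphi)=z^{|T|}(1-\lambda)^{I}\prod_{i\in T}\frac{e^{-1}}{\xi_i!}\prod_{\text{edges }ii'}D(\varphi(i)-\varphi(i')).\tag{2.1}$$

Let $Z_n$ be the sum of $w_1$ over configurations with $|T|=n$. Let $\mathbb Q_n^\beta=w_1/Z_n$, with expectation $\mathbb E_n^\beta$. Under $\mathbb Q_n^\infty$ the image of $T$ is a uniform $n$-site lattice tree containing the origin. This is [6, Theorem 2.5], whose proof also applies to the spread-out model.

A *spatial tree* will mean a compact rooted metric space with a probability measure and a continuous map to $\mathbb R^d$. The distance between two spatial trees is the infimum of those $\delta$ for which there is a correspondence with the following properties. It pairs the roots, it changes distances and spatial positions by at most $\delta$, and it has mass at least $1-\delta$ under some coupling of the two measures. We write $\Rightarrow$ for convergence in law in this Gromov–Hausdorff–Prokhorov topology.

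For $\alpha=(\alpha_1,\alpha_2)\in(0,\infty)^2$, let $\mathcal T_n(\alpha)$ be the tree $T$ under $\mathbb Q_n^\beta$, with the uniform measure, the graph distance divided by $\alpha_1n^{1/2}$, and the map $\varphi/(\alpha_2n^{1/4})$. The mean-field normalisation is $\alpha^0=(1,\sqrt{v_0/d})$.

The *Brownian tree* $\mathcal B$ is the continuum random tree with its mass measure and Brownian embedding [3, 4]. It is compact, its measure has full support, and the image of this measure in $\mathbb R^d$ is ISE. An *$m$-shape* is a tree with leaves labelled $0,\dots,m-1$ and with $m-2$ further vertices, all of degree three. The root and $m-1$ independent samples from $\mathcal B$ span an $m$-shape. For each shape, the edge lengths have density

$$t\,e^{-t^2/2},\qquad t=t_1+\dots+t_{2m-3}.\tag{2.2}$$

Given the lengths, the edge displacements are independent centred Gaussians, with variance $t_j$ in each coordinate.

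**Theorem 2.1** *Let $d>8$. There is $\beta_0\in(0,\infty]$ such that, for each $\beta\in[0,\beta_0]$, there are positive constants $z_c,V,\alpha_1,\alpha_2$ with*

$$Z_n\sim(2\pi V)^{-1/2}z_c^{-n}n^{-3/2},\qquad \mathcal T_n(\alpha)\Rightarrow\mathcal B.$$

*One can take $\beta_0=\infty$ for the nearest-neighbour model with $d$ sufficiently large, and for the spread-out model with $L$ sufficiently large depending on $d$.*

In particular the mass distribution converges to ISE, which at $\beta=0$ is [6, Theorem 2.4]. The range converges in the Hausdorff metric, and the intrinsic and Euclidean diameters converge after rescaling.

In the next two theorems, $\beta=\beta_n$. A sequence $\alpha^{(n)}$ is *admissible* if it stays in a compact subset of $(0,\infty)^2$.

**Theorem 2.2** *Let $d=8$. There is $c_0>0$ such that, if $\beta_n\log n\le c_0$, then $\mathcal T_n(\alpha^{(n)})\Rightarrow\mathcal B$ for some admissible sequence. If $\beta_n\log n\to0$, one can take $\alpha^{(n)}=\alpha^0$.*

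**Theorem 2.3** *Let $d<8$ and $\theta_n=\beta_nn^{(8-d)/4}$.*

*(a) If $\theta_n\to0$, then $\mathcal T_n(\alpha^0)\Rightarrow\mathcal B$.*

*(b) There is $c_0>0$ such that, if $\theta_n\le c_0$ and $\theta_n\not\to0$, then $\mathcal T_n(\alpha^{(n)})\Rightarrow\mathcal B$ fails for every admissible sequence.*

*(c) For the nearest-neighbour model with $d\le3$, and any $\beta_n\in[0,\infty]$, the mass distribution of $\mathcal T_n(\alpha^0)$ converges to ISE if and only if $\theta_n\to0$.*

All the convergence statements come from one criterion. Write $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$, and take norms of Fourier transforms with respect to $dk/(2\pi)^d$ on $[-\pi,\pi]^d$. For $r\ge1$, put

$$\Omega=1-\hat D,\qquad \hat C=\frac1{r^{-1}+\Omega},\qquad p=\|\hat D\hat C\|_4,\qquad q=\|\hat C\|_4,$$

$$\epsilon=\lambda pq^3,\qquad \eta=\lambda r^{-1}\|\hat C\|_5^5.\tag{2.3}$$

Note that $q\ge1/3$ and $p\le q\le2p+2$. Roughly, $\epsilon$ measures the interaction summed over all scales, and $\eta$ measures it at the largest scale.

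**Theorem 2.4** *There is an absolute constant $\epsilon_0>0$ with the following property. Fix $D$, let $n\to\infty$ and $r=\sqrt n$, and let $\beta$ vary so that $\epsilon\le\epsilon_0$ and $\eta\to0$. Then every subsequence has a further subsequence along which $\mathcal T_n(\alpha)\Rightarrow\mathcal B$, for some $\alpha$ with $\alpha_i/\alpha_i^0=1+O(\limsup\epsilon)$. The implied constant is absolute.*

Section 3 contains the estimates on generating functions. Section 4 proves Theorem 2.4, and deduces Theorems 2.1, 2.2 and 2.3(a). The rest of Theorem 2.3 is proved in Section 5.

## 3 The $m$-point functions

Throughout this section $\epsilon\le\epsilon_0$, and we reduce $\epsilon_0$ finitely many times. Constants never depend on $r$ or $\beta$. Those in Proposition 3.1, Lemma 3.2 and the first two bounds of Lemma 3.3 are absolute. For power series in $z$, we write $F\preceq F'$ if each coefficient of $F$ is bounded in absolute value by the corresponding coefficient of $F'$.

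### 3.1 Chains

Suppose that some vertices of a configuration carry labelled marks, and let $S$ be the subtree that they span with the root. Deleting the edges of $S$ leaves a configuration, called a *rib*, rooted at each vertex of $S$. If such a vertex has $j$ children in $S$ and $\xi$ other children, the former can be inserted among the latter in $(\xi+j)!/\xi!$ ways. After summing over these insertions, the weight is therefore a product of three kinds of factor: $D$ for each edge of $S$, $w_z(R)$ for each rib, and

$$1+U(R,R')=(1-\lambda)^{I(R,R')}$$

for each pair of ribs. Here $I(R,R')$ counts pairs of vertices, one from each rib, with the same image. Thus $0\le-U\le\min\{1,\lambda I\}$.

A *chain* $\gamma$ of length $\ell=\ell(\gamma)\ge0$ is a walk $0=\omega_0,\dots,\omega_\ell=x(\gamma)$, with a rib $R_s$ rooted at $\omega_s$ for $1\le s\le\ell$. Its size is $|\gamma|=\sum_s|R_s|$. Writing $U_{st}=U(R_s,R_t)$, we set

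$$w^0(\gamma)=\prod_{s=1}^\ell D(\omega_s-\omega_{s-1})w_z(R_s),\qquad w(\gamma)=w^0(\gamma)\prod_{s<t}(1+U_{st}).$$

Let $g=\sum_nZ_nz^n$. Let $G(x)$ be the total weight of configurations with one marked vertex, located at $x$, and let $A(x)$ be the total weight of chains ending at $x$. Then $A=\delta_0+D*G$. We also put

$$P=D*A,\qquad\Gamma=G+A+P,\qquad\chi=\hat G(0)=zg',\qquad X=1+\chi=\hat A(0).$$

We call the even functions $G,A,P$ *lines*. Let $A_\ell$ be the contribution to $A$ from chains of length $\ell$, and let $u_\ell=\hat A_\ell(0)$.

Discarding factors $1+U$ increases a weight, so $A_{\ell+\ell'}\preceq A_\ell*A_{\ell'}$. Consequently, weighting $A$ or $P$ by its number of steps gives at most $A*A$ or $P*A$ respectively. Similarly, if we mark a further vertex at $y$ in a line $F(x)$, and cut on both sides of its rib, we get at most

$$\sum_{x'}F'(x')\,G(y-x')\,F''(x-x'),\tag{3.1}$$

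where $(F',F'')=(A,A),(P,A),(P,P)$ for $F=G,A,P$. In particular $z\partial_zF\preceq\chi\,F'*F''$ and $z\chi'\preceq\chi X^2$.

Straight paths show that the radius of convergence $z_c$ of $\chi$ is finite. Also $\chi\to\infty$ as $z\uparrow z_c$. Indeed, the partial sums of $\chi$ satisfy $z\chi_N'\le\chi_N(1+\chi_N)^2$, so a bound at $z_c$ would extend beyond $z_c$, uniformly in $N$. We may therefore define $z_*$ by

$$\chi(z_*)=r.$$

Comparison with $\beta=0$ gives $z_*\ge1/2$.

### 3.2 The lace expansion

Call a graph on $\{1,\dots,\ell\}$ connected if every interval $[j,j+1]$ lies in $[s,t]$ for some edge $st$. For $\ell\ge1$, define the *block weight* $a(\gamma)=w^0(\gamma)J(\gamma)$, where $J$ is the sum over connected graphs of $\prod U_{st}$. Thus $J=1$ if $\ell=1$. Expanding the product in $w$ gives

$$w(\gamma)=\sum_{\gamma=\gamma_1\cdots\gamma_j}a(\gamma_1)\cdots a(\gamma_j),\tag{3.2}$$

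where the sum is over all ways of cutting $\gamma$ into nonempty consecutive pieces.

Let $\tilde x=\omega_\ell-\omega_1$, and let $\Pi(x)$ be the sum of $a(\gamma)$ over $\gamma$ with $\ell\ge2$ and $\tilde x=x$. Put $h=g\delta_0+\Pi$. Whenever these sums converge absolutely, (3.2) gives

$$\hat A=\frac1{1-\hat D\hat h},\qquad G=h*A.\tag{3.3}$$

We write $\langle f\rangle=\sum_{\ell(\gamma)\ge2}|a(\gamma)|f(\gamma)$ and $\mathsf c_k(x)=1-\cos k\cdot x$.

**Proposition 3.1** *For $0\le z\le z_*$, we have $|\hat G|,|\hat A|\le6\hat C$ and*

$$\langle\ell\rangle\le C\epsilon,\qquad\langle|\gamma|\rangle\le C\epsilon\chi,\qquad\langle\mathsf c_k(\tilde x)\rangle\le C\epsilon\,\Omega(k).\tag{3.4}$$

**Proof.** We find an absolute constant $K\ge9$ such that the bounds

$$|\hat G|,|\hat A|\le7\hat C,\qquad\|\mathsf c_k\Gamma\|_2\le2Kq^2\Omega(k)\quad\text{for all }k\tag{3.5}$$

imply (3.4), and also imply (3.5) with $6$ and $K$ in place of $7$ and $2K$. The improved bounds hold at $z=0$. The best constants in (3.5) are continuous on $[0,z_*]$, since $\sum_x(1+|x|^2)\Gamma(x)$ is finite and continuous there and $\Omega(k)/|k|^2$ is bounded below. The proposition will therefore follow.

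Assume (3.5), so that $\|\hat\Gamma\|_4\le Cq$ and $\|\hat P\|_4\le Cp$. The resummation of connected graphs [7, 14] gives

$$J=\sum_{N\ge1}\sum_{\mathcal L}\prod_{st\in\mathcal L}U_{st}\prod_{st\in\mathcal C(\mathcal L)}(1+U_{st}).$$

Here $\mathcal L=\{s_1t_1,\dots,s_Nt_N\}$ ranges over *laces*, for which

$$1=s_1<s_2\le t_1<s_3\le t_2<\dots<s_N\le t_{N-1}<t_N=\ell.$$

The set $\mathcal C(\mathcal L)$ of compatible edges contains every $st$ for which $[s,t]$ contains no endpoint of an edge of $\mathcal L$. We keep only these factors $1+U_{st}$, and use $|U|\le\lambda I$ on $\mathcal L$.

The result is a ladder diagram with $N$ cells. Put $t_0=1$ and $s_{N+1}=\ell$. Cell $i$ has a *backbone line* $P$ from $\omega_{t_{i-1}}$ to $\omega_{s_{i+1}}$, a factor $\lambda$, and two lines that meet at the intersection required by $s_it_i$. Cells $i$ and $i+1$ share a *rung*. If $s_{i+1}<t_i$, the rung is the line $P$ between these two times. If $s_{i+1}=t_i$, one rib carries two marks, and the rung is the first line in the bound (3.1) for that rib.

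Let $B=\lambda P*\Gamma*\Gamma$. Since all lines are even, the diagram is at most

$$2^{N-1}\sum_{y_1,\dots,y_{N-1}}\prod_{i=1}^NB(y_i-y_{i-1})\prod_{i=1}^{N-1}\Gamma(y_i),\qquad y_0=y_N=0.\tag{3.6}$$

Each weight in (3.4) can be distributed over the fewer than $4N$ lines, as follows.

- The weight $\ell-1$ is the total number of steps in the backbone lines and the rungs of the first kind. It replaces one of these by $P*A$.
- The weight $|\gamma|$ acts as $z\partial_z$, and (3.6) is a coefficientwise bound. It replaces a backbone line by $\chi P*P$, or another line by $\chi\Gamma*\Gamma$.
- There is a route from $\omega_1$ to $\omega_\ell$ that has at most $3N$ lines and avoids the backbone lines. Since $1-\cos\sum_{i\le j}t_i\le j\sum_{i\le j}(1-\cos t_i)$, the weight $\mathsf c_k(\tilde x)$ replaces a line of this route by $3N\mathsf c_k\Gamma$.

Let $M=1,\ \chi,\ N\Omega(k)$ in the three cases. The new line $f$ satisfies $\|f\|_2\le CMpq$ if it is a backbone line, and $\|f\|_2\le CMq^2$ otherwise.

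A cell containing $f$ has supremum at most $C\lambda q^2\|f\|_2$ if $f$ is its backbone line, and at most $C\lambda pq\|f\|_2$ otherwise. Both are at most $CM\epsilon$. If $f$ is a rung, the Hölder and Hausdorff–Young inequalities bound it together with its two adjacent cells:

$$\sup_{y',y''}\sum_yB(y-y')f(y)B(y''-y)\le\|\hat B\|_{4/3}^2\|f\|_2\le CM\epsilon^2.$$

We sum the other cells from the two ends of the ladder towards $f$. Each of them, with one rung, contributes at most $\|B*\Gamma\|_\infty\le C\epsilon$. The total is at most $NM(C\epsilon)^N$. Summing over $N$ proves (3.4), with a constant that depends only on $K$.

Now take $\epsilon_0$ small in terms of $K$. By (3.3), $\hat h(0)=\chi/X$, so $\|h\|_1\le1+C\epsilon$ and

$$F:=1-\hat D\hat h=\frac{1+\chi\Omega}{1+\chi}+O(\epsilon)\Omega\ge\tfrac15(r^{-1}+\Omega).$$

This gives $|\hat A|,|\hat G|\le6\hat C$.

Next let $F_0=F(l)$ and $F_\pm=F(l\pm k)$, and put $E=\frac12(F_++F_-)-F_0$ and $O=\frac12(F_+-F_-)$. We have $\sum_x\mathsf c_k|D*h|\le C\Omega(k)$. Hence $|E|\le C\Omega(k)$ and, by the Cauchy–Schwarz inequality, $O^2\le C\Omega(k)\Omega(l)$. These constants are absolute. The identity

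$$\frac1{F_+}+\frac1{F_-}-\frac2{F_0}=\frac{2O^2}{F_0F_+F_-}-\frac E{F_0}\Big(\frac1{F_+}+\frac1{F_-}\Big),$$

together with $\Omega(l)\le5F_0$ and Parseval's relation, gives $\|\mathsf c_kA\|_2\le Cq^2\Omega(k)$.

The same bound follows for $G=h*A$ and $P=D*A$, using $\mathsf c_k(x+y)\le2\mathsf c_k(x)+2\mathsf c_k(y)$ and $\|A\|_2\le Cq^2$. The resulting constant for $\Gamma$ is absolute, and we choose $K$ larger than it. □

Letting $k\to0$ in (3.4) also gives $\langle|\tilde x|^2\rangle\le C\epsilon v_0$.

### 3.3 Bounds at fixed size and fixed length

**Lemma 3.2** *For $0\le z\le z_*$, we have $z\chi'=(1+O(\epsilon))\chi X^2$. Also $\chi(z_*e^{-t})\le t^{-1/2}$ for $t>0$, and*

$$|X(z_*e^{-s})|\le C|s|^{-1/2}\qquad(0\le\operatorname{Re}s\le1,\ |\operatorname{Im}s|\le\pi).\tag{3.7}$$

*For every $j\ge1$, $z_*^j[z^j]\chi\le Cj^{-1/2}$.*

**Proof.** The first claim follows by differentiating $X=1/(1-\hat h(0))$ and using (3.4). At $z=z_*e^{-t}$ it gives

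$$1\le\partial_t\chi^{-2}\le6(1+\chi^{-2}).$$

Hence $\chi\le t^{-1/2}$ for all $t$, and $\chi^{-2}\le C(t+r^{-2})$ for $t\le1$.

Put $g_j=Z_jz_*^j$. It follows that $\sum_jj^2g_je^{-tj}\le Ct^{-3/2}$ for $t\le1$, with a matching lower bound for $r^{-2}\le t\le1$. The terms with $j>K/t$ contribute at most $Ce^{-K/2}t^{-3/2}$. So, for a large absolute $K$,

$$\sum_{j\le K/t}j^2g_j\ge ct^{-3/2}\qquad(r^{-2}\le t\le1).$$

Now write

$$\frac1{X(z_*e^{-s})}=\frac1{1+r}+\sum_jg_j(1-e^{-sj})+\sum_{\ell\ge2}a_{z_*}(\gamma)(1-e^{-s|\gamma|}).$$

The first two terms together have real part at least $c|s|^{1/2}$. If $K|s|<r^{-2}$, the first term suffices. If $K|s|>1$, the term $j=1$ suffices. Otherwise take $t=K|s|$ above, and use $\operatorname{Re}(1-e^{-sj})\ge c|sj|^2$ for $|sj|\le1$.

The last term is bounded in absolute value by

$$C\langle1-e^{-|s||\gamma|}\rangle\le C\epsilon\int_0^{|s|}\chi(z_*e^{-t})\,dt\le C\epsilon|s|^{1/2}.$$

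This proves (3.7). Cauchy's formula on the circle $|z|=z_*e^{-1/j}$ then gives $z_*^j[z^j]X^3\le Cj^{1/2}$. The last claim follows because $z\chi'\preceq X^3$. □

In particular $z_*^j[z^j]X^2\le C$. Thus, if $F$ has nonnegative coefficients,

$$E\preceq FX^2\quad\Longrightarrow\quad z_*^j\,|[z^j]E|\le CF(z_*)\quad\text{for all }j.\tag{3.8}$$

**Lemma 3.3** *For $0\le z\le z_*$, $\ell\ge0$ and $j\ge1$,*

$$u_\ell\le\tfrac32,\qquad u_\ell\le3\cdot2^{-\ell/(3X)},\qquad\sum_x|x|^{2j}A_\ell(x)\le C_j\ell^j.$$

**Proof.** Let $a_j$ be the total signed weight of blocks of length $j$, and let $\vartheta=\sum_ja_j=\chi/X\in[0,1)$. By (3.2),

$$\Big(\sum_\ell u_\ell\zeta^\ell\Big)^{-1}=(1-\vartheta\zeta)\Big(1+\frac{1-\zeta}{1-\vartheta\zeta}\sum_{i\ge1}\zeta^i\sum_{j>i}a_j\Big).$$

Use the $\ell^1$ norm on coefficients in $\zeta$. The fraction has norm $2$, and the series multiplying it has norm at most $\langle\ell\rangle$. So the last bracket has an inverse of norm $1+O(\epsilon)$, which proves the first bound.

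Since $\sum u_\ell=X$, some $\ell_0\in[1,3X]$ has $u_{\ell_0}\le1/2$. Submultiplicativity gives the second bound.

By (3.2) and symmetry, the generating function of $\sum_x|x|^2A_\ell(x)$ is

$$\Big(\sum_\ell u_\ell\zeta^\ell\Big)^2\sum_\gamma a(\gamma)|x(\gamma)|^2\zeta^{\ell(\gamma)}.$$

This gives the case $j=1$. For $j\ge2$, let $M_j(\ell)=\sum_xx_1^{2j}A_\ell(x)$, and bound $A_\ell$ by the convolution of its two halves. Odd moments vanish, so induction on $j$ gives

$$M_j(\ell)\le\tfrac32\big(M_j(\lfloor\ell/2\rfloor)+M_j(\lceil\ell/2\rceil)\big)+C\ell^j.$$

As $3\cdot2^{-j}<1$, induction on $\ell$ completes the proof. □

### 3.4 Factorisation at branch points

Fix $m\ge3$ and an $m$-shape $\sigma$, with edges oriented away from the leaf $0$. Place a chain $\gamma_j$ on each edge $j$, starting where the chain on the parent edge ends. Give this family the weight $\prod_jw(\gamma_j)\prod(1+U)$, where the second product is over pairs of ribs in different chains.

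If the first chain is nonempty, the family represents a configuration with $m-1$ marks, whose root has been displaced by one independent step. Every marked configuration has such a representation. A representation with no empty chain is unique.

For $\nu_j\ge0$ and $\kappa_j\in\mathbb R^d$, let $t_\sigma(z)$ be the sum over nonempty chains of this weight multiplied by $\prod_je_{\nu_j,\kappa_j}(\gamma_j)$, where

$$e_{\nu,\kappa}(\gamma)=\exp\big(-\nu\,\ell(\gamma)/r+i\kappa\cdot x(\gamma)/\sqrt r\big).$$

Also put $\mathcal A_{\nu,\kappa}(z)=\sum_\gamma w(\gamma)e_{\nu,\kappa}(\gamma)$.

Fix an integer $\rho\in[1,r]$, and let

$$\delta=\sqrt{\rho/r}+\eta r/\rho.$$

A power series is *negligible* if it is $\preceq FX^2$ for some $F$ with $F(z_*)\le C\delta r^{2m-5}$. Its values on $|z|\le z_*$ are then $O(\delta r^{2m-3})$. By (3.8), its coefficients multiplied by $z_*^j$ are $O(\delta r^{2m-5})$.

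**Proposition 3.4** *Marked configurations whose representation has an empty chain have negligible total weight. There is a real number $V_\rho$, independent of $m$ and $\sigma$, such that*

$$t_\sigma=\mathcal V\prod_{j=1}^{2m-3}\mathcal A_{\nu_j,\kappa_j}+E.$$

*Here $E$ is negligible, $|\mathcal V|\le C$ on $|z|\le z_*$, and*

$$\mathcal V(z_*e^{-s/r^2})=V_\rho^{m-2}+O(\delta),$$

*uniformly for bounded $s,\nu_j,\kappa_j$ with $\operatorname{Re}s\ge0$.*

**Proof.** Families in which some chain is shorter than $2\rho$ contribute $\preceq C\big(\sum_{\ell<2\rho}u_\ell\big)X^{2m-4}$. This is negligible by Lemma 3.3. We now assume that every chain has length at least $2\rho$.

At each branch point, consider the last $\rho$ ribs of the incoming chain and the first $\rho$ ribs of the two outgoing chains. We retain the interactions between different chains within these sets, and remove all other interactions between different chains. The error is bounded by the sum of $\lambda I(R,R')$ over removed pairs, with all remaining interactions between chains discarded.

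Cut the two chains concerned at $R$ and $R'$. The path between these ribs has at least $\rho$ steps, and it meets $i\ge2$ chains. With the intersection, it forms a loop of $i+2$ lines. The rest of the diagram contributes $X^{2m-1-i}$, and this exponent is at least $2$.

If $i\ge3$, the loop is at most $\lambda\Gamma^{*(i+2)}(0)\le C\eta r^{i-2}$ at $z_*$. If $i=2$, we first multiply by the length of the path divided by $\rho$. This adds a line, and bounds the loop by $C\lambda\rho^{-1}\Gamma^{*5}(0)\le C\eta r/\rho$. In both cases the error is negligible.

Next apply (3.2) to each chain. Single out the blocks containing positions $\rho$ and $\ell-\rho+1$, and resum the others. If these two blocks are distinct, the chain is the concatenation of three parts:

- a *head*, made of a chain of some length $j<\rho$ with weight $w$, followed by a block of length at least $\rho-j$;
- an arbitrary chain with weight $w$;
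- a *tail*, defined like a head but in the opposite order.

At $z_*$, the total absolute weight of heads, or of tails, is at most $\frac32\sum_\gamma|a(\gamma)|\ell(\gamma)\le C$. If the two blocks coincide, we have a head followed by a chain shorter than $\rho$. These terms have absolute weight at most $C\rho$.

We discard the terms of the second kind, one chain at a time. Each error contains one such term and $2m-4$ other chains. Each of those is $\preceq X$ times a series bounded at $z_*$, so the error is negligible.

The retained interactions involve only heads and tails. The middle chains therefore sum to $\prod_j\mathcal A_{\nu_j,\kappa_j}$. What remains is $\mathcal V$, a product of bounded factors, one for each branch point and one for each leaf.

Let $\Lambda$ be the signed weight of heads or tails at $z_*$. We claim that

$$\sum_\gamma|\Lambda(\gamma)|\Big(\frac{|\gamma|}{r^2}+\frac{\ell(\gamma)+|x(\gamma)|^2}r\Big)\le C\frac\rho r.\tag{3.9}$$

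For the part of length $j<\rho$, use Lemma 3.3 and $z\partial_zu_j\le\chi\sum_{i<j}u_iu_{j-1-i}\le Cjr$, and then sum over $j$ against the weight of blocks of length at least $\rho-j$. For the block, use (3.4) and $\sum_{j<\rho}u_j\le2\rho$. This proves (3.9).

By (3.9) and the Cauchy–Schwarz inequality, setting $s,\nu_j,\kappa_j$ to zero changes each factor of $\mathcal V$ by $O(\sqrt{\rho/r})$. All branch points then have the same factor, which we call $V_\rho$. By (3.2), each leaf has the factor $X^{-1}\sum_{\ell\ge\rho}u_\ell=1+O(\rho/r)$. □

## 4 Convergence to the Brownian tree

In Sections 4.1 and 4.2 we prove Theorem 2.4. Thus $r=\sqrt n$ and $\eta\to0$, and we choose $\rho$ so that $\delta\to0$.

### 4.1 Subtrees spanned by samples

Put

$$\psi(s,\nu,\kappa)=r^{-1}\mathcal A_{\nu,\kappa}(z_*e^{-s/r^2}),\qquad\psi_0(s)=\psi(s,0,0).$$

For $\operatorname{Re}s\ge0$ we have $|\psi|\le2$. By (3.2), symmetry and (3.4),

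$$|1/\psi-1/\psi_0|\le C(\nu+|\kappa|^2).\tag{4.1}$$

**Lemma 4.1** *Every subsequence has a further subsequence along which $V_\rho\to V$ and, for $\operatorname{Re}s>0$,*

$$\psi(s,\nu,\kappa)\to\Big(\sqrt{1+2Vs}+b\nu+\frac{v|\kappa|^2}{2d}\Big)^{-1}.$$

*Each of $V$, $b$ and $v/v_0$ is $1+O(\limsup\epsilon)$.*

**Proof.** Differentiating in $s$ marks one more vertex. Proposition 3.4 with $m=3$ therefore gives, for bounded real $s\ge0$,

$$-\partial_s\psi=V_\rho\,\psi^2\psi_0+O(\delta).\tag{4.2}$$

Since $\psi_0(0)=1+1/r$, Lemma 3.2 shows that $V_\rho=1+O(\epsilon)+o(1)$. Pass to a subsequence on which $V_\rho\to V$.

By (4.1) and the proof of Lemma 3.2, $1/\psi$ is bounded for bounded $s$. Hence $\partial_s(1/\psi)=V\psi_0+o(1)$. It follows that $1/\psi_0\to\sqrt{1+2Vs}$, and that $\Delta(s)=1/\psi-1/\psi_0$ satisfies $\Delta(s)-\Delta(0)\to0$.

We identify $\Delta$ by taking $s$ large. Define

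$$b(z)=\sum_\gamma a(\gamma)\ell(\gamma),\qquad v(z)=\sum_\gamma a(\gamma)|x(\gamma)|^2.$$

By (3.4), both $b(z)$ and $v(z)/v_0$ equal $\chi/X+O(\epsilon)$. By (3.2), $\sum w\ell=b(z)X^2$ and $\sum w|x|^2=v(z)X^2$. Lemma 3.3 and the Cauchy–Schwarz inequality give $\sum w(\ell^2+|x|^4)\le CX^3$. Taylor's theorem now shows that, when $\psi_0(s)$ is small,

$$\Delta(s)=b(z)\nu+\frac{v(z)|\kappa|^2}{2d}+O(\psi_0(s)),\qquad z=z_*e^{-s/r^2}.$$

Pass to a subsequence along which $b(z)$ and $v(z)$ converge for every integer $s$, and then let $s\to\infty$. This shows that $\Delta(0)$ converges to $b\nu+v|\kappa|^2/2d$ for suitable $b$ and $v$. The lemma follows for real $s$, and Vitali's theorem extends it to complex $s$. □

Apply Cauchy's formula to Proposition 3.4 on the circle $z=z_*e^{-s/n}$, where $\operatorname{Re}s=1$ and $|\operatorname{Im}s|\le\pi n$. By (3.7), (4.1) and $|\psi|\le2$, we have $|\psi|\le C|s|^{-1/2}$ there. Since $2m-3\ge3$, dominated convergence gives

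$$n^{5/2-m}z_*^n[z^n]t_\sigma\to\frac{V^{m-2}}{2\pi i}\int_{1-i\infty}^{1+i\infty}e^s\prod_j\Big(\sqrt{1+2Vs}+b\nu_j+\frac{v|\kappa_j|^2}{2d}\Big)^{-1}ds.$$

Write each reciprocal as the integral of an exponential, and use

$$e^{-t\sqrt{1+2Vs}}=\int_0^\infty\frac{t\sqrt V}{\sqrt{2\pi y^3}}\,e^{-Vt^2/(2y)-y/(2V)}\,e^{-sy}\,dy.\tag{4.3}$$

Put $\alpha_1=b/\sqrt V$ and $\alpha_2^2=v/(d\sqrt V)$. After rescaling the integration variables, the limit becomes

$$\frac{e^{-1/(2V)}}{\sqrt{2\pi V}}\int_{\mathbb R_+^{2m-3}}t\,e^{-t^2/2}\prod_je^{-t_j(\alpha_1\nu_j+\alpha_2^2|\kappa_j|^2/2)}\,dt_j,\qquad t=\sum_jt_j.\tag{4.4}$$

The case $m=3$, $\nu_j=\kappa_j=0$ gives

$$z_*^nZ_n\sim e^{-1/(2V)}(2\pi V)^{-1/2}n^{-3/2}.\tag{4.5}$$

Divide (4.4) by this and compare with (2.2). We conclude that the mutual distances and the positions of the root and any fixed number of independent samples from $\mathcal T_n(\alpha)$ converge jointly to those for $\mathcal B$.

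### 4.2 Control of all vertices

Let $T_i$ consist of $i$ and its descendants, and let $T^{[N]}=\{i:|T_i|\ge N\}$. Suppose that $i$ is an ancestor of $i'$. The ribs from the parent of $i'$ down to $i$ form a chain $\gamma_{ii'}$, of size $|T_i|-|T_{i'}|$ and displacement $\varphi(i)-\varphi(i')$.

Cutting out this chain leaves $T_{i'}$ and a chain from $i$ to the root. At sizes $j$ and $j'$, these have $z_*$-weights at most $Cj^{-3/2}$ and $C(1+j')^{-1/2}$, by Lemma 3.2. The sum of the products over $j\ge N$, with $j+j'$ fixed, is at most $C/N$. With (4.5), this gives for $f\ge0$

$$\mathbb E_n^\beta\sum_{(i,i')}f(\gamma_{ii'})\le\frac{Cn^{3/2}}N\sum_{\ell(\gamma)=\ell}w_{z_*}(\gamma)f(\gamma).\tag{4.6}$$

The sum on the left is over ancestor–descendant pairs in $T^{[N]}$ at distance $\ell$.

First let $\ell_N=\lceil(nN)^{1/4}\rceil$. Suppose that an ancestral line has $2\ell_N$ vertices with $N\le|T_i|<2N$. Then it contains $\ell_N\ge\sqrt N$ pairs at distance $\ell_N$ with $|\gamma_{ii'}|\le N$. Take $f=e^{1-|\gamma|/N}$ in (4.6), and apply Lemma 3.3 at $z_*e^{-1/N}$, where $X\le2\sqrt N$. The probability of such a line is at most

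$$C(n/N)^{3/2}\exp\big(-c(n/N)^{1/4}\big).\tag{4.7}$$

Next let $\operatorname{osc}(N,\ell)$ be the maximum of $|\varphi(i)-\varphi(i')|$ over ancestor–descendant pairs in $T^{[N]}$ at distance at most $\ell$. Let $M_j$ be $2^{-j}$ times the sum of $|\varphi(i)-\varphi(i')|^{12}$ over such pairs at distance exactly $2^j$.

On an ancestral segment of $T^{[N]}$ with $2^{j+1}$ vertices, the averages of $\varphi$ over the two halves differ by at most $M_j^{1/12}$, by Jensen's inequality. We iterate this, and cover an arbitrary segment by two overlapping segments of dyadic length. The result is

$$\operatorname{osc}(N,\ell)\le4\sum_{2^j\le\ell}M_j^{1/12}.$$

By (4.6) and Lemma 3.3,

$$\mathbb E_n^\beta\operatorname{osc}(N,\ell)\le C\big(n^{3/2}N^{-1}\ell^5\big)^{1/12}.\tag{4.8}$$

In particular, $\mathbb E_n^\beta\operatorname{osc}(N,2\ell_N)\le Cn^{1/4}(N/n)^{1/48}$.

Fix a small $\delta_1>0$, and let $N_0$ be the largest power of two below $\delta_1n$. Let $\bar\imath$ be the nearest vertex of $T^{[N_0]}$ to $i$. Follow the ancestral line from $i$ to $\bar\imath$ through the sets $T^{[N]}$, for $N=1,2,4,\dots,N_0$. Outside the events in (4.7), the stage starting in $T^{[N]}$ has length at most $2\ell_N$, and displacement at most $\operatorname{osc}(N,2\ell_N)$. Summing over $N$ gives

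$$\max_i\big(n^{-1/2}\operatorname{dist}(i,\bar\imath)+n^{-1/4}|\varphi(i)-\varphi(\bar\imath)|\big)\to0\tag{4.9}$$

in probability, as $n\to\infty$ and then $\delta_1\to0$.

The map $i\mapsto\bar\imath$ does not increase distances, and (4.8) gives

$$\mathbb E_n^\beta\operatorname{osc}(N_0,\delta_2\sqrt n)\le Cn^{1/4}(\delta_2^5/\delta_1)^{1/12}.$$

Consequently

$$\max_{\operatorname{dist}(i,i')\le\delta_2\sqrt n}n^{-1/4}|\varphi(i)-\varphi(i')|\to0\tag{4.10}$$

in probability, as $n\to\infty$ and then $\delta_2\to0$.

**Proof of Theorem 2.4.** Work along a subsequence given by Lemma 4.1. The tree $T^{[N_0]}$ has at most $2/\delta_1$ leaves, and each has at least $\delta_1n/2$ descendants. So the subtree spanned by the root and sufficiently many samples contains $T^{[N_0]}$ with probability close to one, uniformly in $n$.

Consider the largest distance from a point of this spanned subtree to a longer list of samples. Up to one edge, it is a continuous function of the matrix of distances between the samples and the root. In $\mathcal B$ it tends to zero as the list grows. Thus Section 4.1 and (4.9) imply the following: for each $\delta_2>0$, a sufficiently large fixed number of samples is $\delta_2$-dense in $\mathcal T_n(\alpha)$, with probability close to one for large $n$.

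The masses of the Voronoi cells of these samples are approximated by the frequencies in a much larger sample, uniformly over the underlying space. Pair each point with all samples in its cell. With (4.10), this shows that $\mathcal T_n(\alpha)$ is close to the finite spatial tree formed by the root and the larger sample, with its empirical measure.

The same approximation holds for $\mathcal B$, and the finite spatial trees converge by Section 4.1. Hence $\mathcal T_n(\alpha)\Rightarrow\mathcal B$. □

### 4.3 Dependence on the dimension

For fixed $D$, we have $\Omega(k)\asymp|k|^2$. Hence $q^4$ is bounded in $r$ for $d>8$, is $O(1+\log r)$ for $d=8$, and is $O(r^{(8-d)/2})$ for $d<8$.

**Proof of Theorem 2.1.** For small $\beta$, we have $\epsilon\le\epsilon_0$ for all $r$. To allow every $\beta$, it suffices to show that $\sup_rp\to0$ as $d\to\infty$ or as $L\to\infty$.

In the nearest-neighbour model, $p\le\|\hat D\|_8\|1/\Omega\|_8$. The first factor is at most $(2d)^{-1/8}$. The second is finite for $d\ge17$, and is nonincreasing in $d$ by Jensen's inequality. In the spread-out model, $\Omega(k)\ge c_d\min\{1,L^2|k|^2\}$ by [16], and this gives $p^4=O(L^{-d})$.

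Also $\|\hat C\|_5^5\le r^{3/4}\int\Omega^{-17/4}$, so $\eta=O(r^{-1/4})$. Thus Theorem 2.4 applies, and it remains to show that $b,v,V$ do not depend on the subsequence.

The bounds (3.4) hold for all $z<z_c$. So $b(z)$ and $v(z)$ converge as $z\uparrow z_c$, by dominated convergence.

For $V$, take $\rho=\lceil r^{5/6}\rceil$, so that $\delta=O(r^{-1/12})$. By (4.2), which holds for all large real $r$, the ratio $z\chi'/X^3$ varies by $O(r^{-1/12})$ while $\chi$ increases from $r/2$ to $r$. Summing over dyadic $r$ shows that this ratio converges, and its limit is $V$.

Integration now gives $\chi^{-2}\sim2V\log(z_c/z)$, and hence $(z_c/z_*)^n\to e^{1/(2V)}$. The formula for $Z_n$ follows from (4.5). □

**Proof of Theorems 2.2 and 2.3(a).** For $d=8$, we have $\epsilon\le C\beta_n\log n$ and $\eta\le C\beta_n$. For $d<8$, both $\epsilon$ and $\eta$ are at most $\lambda q^4\le C\theta_n$. So Theorem 2.4 applies.

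If $\epsilon\to0$, every subsequential value of $\alpha$ is $\alpha^0$. Otherwise, choose $\alpha^{(n)}\in\prod_i[\alpha_i^0/2,2\alpha_i^0]$ to minimise, within $1/n$, the Prokhorov distance between the laws of $\mathcal T_n(\alpha^{(n)})$ and $\mathcal B$. By Theorem 2.4 this distance tends to zero. □

## 5 Below eight dimensions

**Proof of Theorem 2.3(b).** Let $y_1,y_2$ be the displacements of two independent uniform vertices from their most recent common ancestor. With $e_1$ the first unit vector, put

$$k=n^{-1/4}e_1,\qquad S(y)=\sin k\cdot y,\qquad Y_n=\mathbb E_n^\beta[S(y_1)S(y_2)].$$

In $\mathcal B$, the two displacements are conditionally independent and symmetric. So convergence to $\mathcal B$ with an admissible normalisation implies $Y_n\to0$.

We will prove that there is $c_1>0$ such that

$$Y_n/\theta\to-c_1\quad\text{whenever }n\to\infty\text{ and }0<\theta=\beta n^{(8-d)/4}\to0.\tag{5.1}$$

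It follows that $Y_n\le-c_1\theta/2$ for all sufficiently large $n$ and all $\theta$ below some $c_0$. This proves the theorem.

In the regime of (5.1), Section 4.1 applies with $V=b=1$ and $v=v_0$. Also $\beta q^4=O(\theta)$. Cutting at the common ancestor shows that $n^2Z_nY_n$ is the coefficient of $z^n$ in

$$\sum w(\gamma_0)w(\gamma_1)w(\gamma_2)\,e^{-\beta(I_{01}+I_{02}+I_{12})}\,S(x(\gamma_1))S(x(\gamma_2)).$$

Here $\gamma_0$ is nonempty and ends where $\gamma_1$ and $\gamma_2$ begin, and $I_{ij}$ counts intersections between $\gamma_i$ and $\gamma_j$.

Use $e^{-\beta I}=1-\beta I+O(\beta^2I^2)$. The constant term and the terms $I_{01},I_{02}$ vanish, by reflection of $\gamma_1$ or $\gamma_2$. Let $n_\gamma(y)$ be the number of vertices of $\gamma$ at $y$. The term $I_{12}$ is

$$-\beta\chi\sum_y\Phi(y)^2,\qquad\Phi(y)=\sum_\gamma w(\gamma)S(x(\gamma))\,n_\gamma(y).$$

To bound the second-order term, apply (3.1) twice. This gives $\sum_\gamma w(\gamma)n_\gamma(y)n_\gamma(y')\preceq CX\,\Xi(y,y')$, and likewise for $\gamma_0$ viewed from its endpoint, where

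$$\hat\Xi(l,l')=\hat\Gamma(l)\hat\Gamma(l')\hat\Gamma(l+l')\big[\hat\Gamma(l)+\hat\Gamma(l')+\hat\Gamma(l+l')\big].$$

The Cauchy–Schwarz inequality gives $\|\Xi\|_2^2\le Cq^8$ at $z_*$. The second-order term is $\preceq C\beta^2X^3\sum\Xi^2$. By (3.8), its $n$th coefficient times $z_*^n$ is $O(\theta^2\sqrt n)$.

Next, discard the interactions between the three lines in the decomposition (3.1) of $\Phi$. This replaces $\Phi$ by

$$\Phi^0=\hat A(k)\,G*(SP).$$

Both $\Phi$ and $\Phi^0$ are $\preceq X\,\Gamma*\Gamma$. An intersection between two of the three lines creates a loop of four lines, by (3.1). Hence $\Phi-\Phi^0\preceq X\,\Gamma*W*\Gamma$, for some $W\ge0$ with $\|W\|_1\le C\lambda q^4$ at $z_*$. By (3.8), replacing $\Phi$ by $\Phi^0$ causes another error $O(\theta^2\sqrt n)$.

We are left with $-\beta\chi\hat A(k)^2\mathcal I(z)$, where $\mathcal I=\sum_y(G*(SP))(y)^2$. On $|z|\le z_*$ we have $|\mathcal I|\le Cq^4$. For real $z$,

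$$\mathcal I=\frac14\int\hat G(l)^2\big(\hat P(l+k)-\hat P(l-k)\big)^2\frac{dl}{(2\pi)^d}.$$

Put $\Psi(\kappa)=(\sqrt{1+2s}+v_0|\kappa|^2/2d)^{-1}$. Since $d<8$, the function $(1+|\kappa|^2)^{-4}$ is integrable. So Proposition 3.1, Lemma 4.1 and dominated convergence give, for real $s>0$,

$$r^{(d-8)/2}\mathcal I(z_*e^{-s/n})\to\Big(\frac{v_0}d\Big)^2\int_{\mathbb R^d}\kappa_1^2\,\Psi(\kappa)^2\Psi(\kappa+e_1)^2\Psi(\kappa-e_1)^2\frac{d\kappa}{(2\pi)^d}.$$

Vitali's theorem extends this to $\operatorname{Re}s>0$.

On the circle used in Section 4.1, $|\chi\hat A(k)^2|\le Cr^3|s|^{-3/2}$. We can therefore pass to the limit in Cauchy's formula. The $n$th coefficient of the remaining term, multiplied by $z_*^n$, is $-(c+o(1))\theta\sqrt n$. Here $c$ is the inverse Laplace transform, at $1$, of a positive mixture of products of functions $\Psi$. By (4.3), $c>0$. Dividing by $z_*^nn^2Z_n$ and using (4.5) proves (5.1). □

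**Proof of Theorem 2.3(c).** Sufficiency is part (a). For necessity, let $\hat\mu_n(\kappa)=n^{-1}\sum_{j\in T}e^{i\kappa\cdot\varphi(j)/n^{1/4}}$. By Parseval's relation,

$$H_n:=n^{d/4-2}(2I+n)=\int_{\|\kappa\|_\infty\le\pi n^{1/4}}|\hat\mu_n(\kappa)|^2\frac{d\kappa}{(2\pi)^d}.$$

The measure $\mathbb Q_n^\beta$ is $\mathbb Q_n^0$ tilted by $e^{-\theta H_n/2}$, where $\theta=\beta n^{(8-d)/4}$. Hence $\mathbb E_n^\beta H_n$ is nonincreasing in $\beta\in[0,\infty]$. Let $H_n^M$ be the part of the integral with $|\kappa|\le M$. It is a bounded continuous function of the mass distribution.

At $\beta=0$, the tree has the law of a uniform labelled tree. The distance between two independent uniform vertices therefore equals $j$ with probability

$$f_j=\frac{j+1}n\prod_{i=1}^j\Big(1-\frac in\Big);$$

see [21]. Thus $\mathbb E_n^0|\hat\mu_n(\kappa)|^2=\sum_jf_j\hat D(\kappa n^{-1/4})^j$, which is at most $n^{-1}(1-|\hat D|)^{-2}$. Where $\hat D\le0$ it is also $O(n^{-1/2})$, by summation by parts, because $f$ is unimodal with maximum $O(n^{-1/2})$.

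For $d\le3$, the region $\hat D\le0$ therefore contributes $o(1)$. The rest of the region $|\kappa|>M$ contributes $O(M^{d-4})$. So

$$\lim_{M\to\infty}\limsup_{n\to\infty}\mathbb E_n^0(H_n-H_n^M)=0.$$

It follows that, at $\beta=0$, $H_n$ converges in law, with convergence of means, to the squared $L^2$ norm $H$ of the density of ISE scaled by $\alpha_2^0$.

The variable $H$ is not constant. Indeed, given the continuum tree, the embedding is a continuous centred Gaussian field. So ISE lies in any given ball about the origin with positive probability, and on this event $H$ is at least the reciprocal of the volume of the ball.

Now suppose that $\theta_n\ge\theta>0$ along a subsequence. Monotonicity gives

$$\limsup_n\mathbb E_n^{\beta_n}H_n\le\frac{\mathbb E[He^{-\theta H/2}]}{\mathbb E[e^{-\theta H/2}]}<\mathbb EH.$$

Convergence to ISE would instead give $\liminf_n\mathbb E_n^{\beta_n}H_n\ge\sup_M\lim_n\mathbb E_n^{\beta_n}H_n^M=\mathbb EH$. This is a contradiction. □
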